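\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\newcommand{\D}{\mathsf{D}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cat}[1]{\mathsf{#1}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\kos}{/\!\!/}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\tExt}{\widehat{\operatorname{Ext}}{}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
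\DeclareMathOperator{\thick}{\mathsf{thick}}
\DeclareMathOperator{\stmod}{\mathsf{stmod}}
\DeclareMathOperator{\StMod}{\mathsf{StMod}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}
{\Large\bf Thick Subcategories for Connected Local Hopf Algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\begin{minipage}{105mm}
\textbf{Abstract}
\medskip

\footnotesize
Let $H$ be a finite-dimensional Hopf algebra such that $H$ and its dual are both local, for example a connected graded Hopf algebra. We prove that cohomological support classifies the thick and the localizing subcategories of the stable module category of $H$. No commutativity, cocommutativity or braiding is assumed.

It follows that support varieties over $H$ have the tensor product property, and that the conjecture of Nakano, Vashaw and Yakimov on the spectrum of a stable category is true for $H$. The same results hold for every local Hopf algebra with a central series.

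\bigskip
\noindent\textit{MSC}: 16T05, 16E45, 18G65, 18G80

\bigskip
\noindent\textit{Keywords.} Hopf algebra, cobar construction, support variety, thick subcategory, tensor product property, stratification
\end{minipage}
\end{center}

\bigskip

\section*{Introduction}

The modules over a finite-dimensional Hopf algebra $H$ can rarely be classified, but one can hope to decide when one module is built from another by extensions, syzygies and direct summands. This is the problem of classifying the thick subcategories of the stable category $\stmod H$. Benson, Carlson and Rickard \cite{BCR} solved it for finite $p$-groups: the only invariant is the cohomological support. Hovey and Palmieri \cite{HP} took up the problem for connected graded cocommutative Hopf algebras, and Friedlander and Pevtsova \cite{FP} classified the thick tensor ideals for all finite group schemes. The corresponding theorems for infinite-dimensional modules are in \cite{BIK3,BIKP}.

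Much less is known without cocommutativity. Benson and Witherspoon \cite{BW} showed that the support of a tensor product need not be the intersection of the supports. There are positive results for particular families, among them coordinate algebras of finite group schemes, quantum complete intersections, quantum Borel algebras and certain Drinfeld doubles \cite{NP1,NP2,FN,NVY1,NVY2}. Nakano, Vashaw and Yakimov \cite{NVY2} conjectured a description of the prime spectrum, and of the thick ideals, of the stable category of any finite tensor category. It is stated in terms of a subring of the cohomology ring, the categorical center. When $H$ is local this subring is the whole ring
\[
R_H=\Ext^*_H(k,k),
\]
and every thick subcategory is an ideal. The conjecture then predicts that the theorem of Benson, Carlson and Rickard holds for $H$ without change.

We prove this for all connected graded Hopf algebras, and in fact for a larger class. A local Hopf algebra has a \emph{central series} if it can be reduced to the base field $k$ by repeatedly factoring out central Hopf subalgebras (Definition~\ref{def:series}). The cohomology of such a Hopf algebra is finitely generated (Theorem~\ref{thm:fg}), so each finite-dimensional module $M$ has a closed support $\supp M\subseteq\Proj R_H$.

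\begin{maintheorem}\label{thmA}
Let $H$ be a finite-dimensional local Hopf algebra with a central series. Then support gives a bijection between the thick subcategories of $\stmod H$ and the specialization closed subsets of $\Proj R_H$.
\end{maintheorem}

See Theorem~\ref{thm:thick} for the proof. Applying this result to $H\otimes H$, we obtain a statement about the stable category $\StMod H$ of all $H$-modules.

\begin{maintheorem}\label{thmB}
For $H$ as in Theorem~\ref{thmA}, the category $\StMod H$ is stratified by $R_H$ in the sense of Benson, Iyengar and Krause. In particular, its localizing subcategories correspond bijectively to the subsets of $\Proj R_H$.
\end{maintheorem}

This appears below as Theorem~\ref{thm:strat}. The next two consequences of Theorem~\ref{thmA} are derived in Section~\ref{sec:tpp}.

\begin{maincorollary}\label{corC}
For $H$ as in Theorem~\ref{thmA} and all finite-dimensional $H$-modules $M$ and $N$,
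\[
\supp(M\otimes N)=\supp M\cap\supp N .
\]
\end{maincorollary}

\begin{maincorollary}\label{corD}
For $H$ as in Theorem~\ref{thmA}, the noncommutative Balmer spectrum of $\stmod H$ is homeomorphic to $\Proj R_H$. Thus the Nakano--Vashaw--Yakimov conjecture holds for $H$.
\end{maincorollary}

A central series is often automatic. Recall that $H$ is \emph{connected} if its dual algebra $H^*$ is local.

\begin{maincorollary}\label{corE}
All of the above conclusions hold if $H$ is a finite-dimensional Hopf algebra that is both local and connected. In particular, they hold for every finite-dimensional graded Hopf algebra $H=\bigoplus_{n\ge0}H_n$ with $H_0=k$.
\end{maincorollary}

This follows from Proposition~\ref{prop:bilocal}. The class of connected local Hopf algebras is closed under Hopf subalgebras, quotients, duals, Drinfeld doubles and cocycle deformations (Example~\ref{ex:closure}). We do not settle the conjecture for arbitrary finite tensor categories, and our argument does not apply to local Hopf algebras without a central series. Graded Hopf algebras are understood without the Koszul sign rule, so those of topology are included when the characteristic is $2$ or the grading is even.

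The proofs for group schemes detect projectivity on elementary subgroups or on $\pi$-points. The method of Negron and Pevtsova \cite{NP1,NP2} uses a presentation of $H$ as a noncommutative complete intersection. We use neither. After tensoring $H$ with $k[w]/(w^p)$, central elements $z$ with $z^p=0$ give algebra automorphisms $w\mapsto w+z$, in the spirit of Carlson's shifted subgroups \cite{Ca1}. We show that the modules supported at a closed point are generated by the translates of any non-projective one under a \emph{finite} group of these automorphisms. A connectedness argument then shows that one translate is enough.

There are three parts. Part I contains Sections~\ref{sec:back} and~\ref{sec:cobar}, which introduce central series and establish finite generation of cohomology by adapting an argument of Wilkerson \cite{Wi}.

Part II concerns a single closed point. Supports are reviewed in Section~\ref{sec:supp}, the connectedness statement is in Section~\ref{sec:conn}, and the main induction is carried out in Section~\ref{sec:shear}.

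Part III passes from closed points to the whole spectrum. Theorem~\ref{thmA} and Corollaries~\ref{corC} and~\ref{corD} are proved in Section~\ref{sec:thick}, and Theorem~\ref{thmB} in Section~\ref{sec:loc}. Section~\ref{sec:ex} has examples.

\part{Central series and cohomology}

\section{Background on local Hopf algebras}\label{sec:back}

Here we set up notation for modules and Koszul objects, and we show that connected local Hopf algebras have central series. Our general reference for Hopf algebras is \cite{Mo}.

\subsection{Conventions}

The base field $k$ has characteristic $p>0$. Nothing is lost by this, since in characteristic zero the only finite-dimensional local Hopf algebra is $k$. All Hopf algebras are finite-dimensional. They are self-injective, and they are free over their Hopf subalgebras by the Nichols--Zoeller theorem. The augmentation ideal is written $H^+$, and $H$ is \emph{local} if $H^+$ is nilpotent. Modules are left modules, and are finite-dimensional unless we say otherwise.

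Let $H$ be local. Write $\D(H)$ for its bounded derived category, $\Sigma$ for the shift, and $\Hom^*(M,N)$ for graded morphisms in $\D(H)$. As $k$ is the only simple module, $\D(H)=\thick(k)$. An object is \emph{perfect} if it lies in $\thick(H)$. Minimal resolutions show that
\begin{equation}\label{eq:perfect}
M\text{ is perfect}\iff \dim\Hom^*(M,k)<\infty\iff\dim\Hom^*(k,M)<\infty .
\end{equation}
We have $\stmod H=\D(H)/\thick(H)$, and we write $\tExt^*$ for graded morphisms in the stable category. For a class $\mathcal S$ of objects, $\gen{\mathcal S}$ is the thick subcategory of $\D(H)$ generated by $\mathcal S$ and $H$. We identify it with the thick subcategory of $\stmod H$ generated by $\mathcal S$.

The ring $R_H$ is graded commutative. It depends only on the algebra $H$, and a homomorphism $\varphi$ of local algebras induces a map $\varphi^*$ on cohomology. We also write $\varphi^*$ for restriction of modules and $\varphi_!$ for its left adjoint. If $\varphi$ is a Hopf algebra map, then $\varphi^*$ preserves tensor products and duals, and adjunction gives the projection formulas
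\begin{equation}\label{eq:proj}
\varphi_!(\varphi^*K\otimes T)\cong K\otimes\varphi_!T,\qquad
\varphi_!(T\otimes\varphi^*K)\cong\varphi_!T\otimes K .
\end{equation}
They hold for the derived functor of $\varphi_!$ as well, by taking a projective resolution of $T$.

\subsection{Koszul objects}

By an \emph{even class} we mean a homogeneous element of $R_H$ of positive even degree. An even class $\zeta$ of degree $n$ defines a natural transformation
\[
\zeta_M=\zeta\otimes M\colon\Sigma^{-n}M\to M
\]
on $\D(H)$ and on $\StMod H$. This makes all graded morphism spaces into modules over the even subring $R_H^{\mathrm{ev}}$, compatibly with long exact sequences. On $\Hom^*(k,M)$ and $\Hom^*(M,k)$ the action is Yoneda composition.

Let $M\kos\zeta$ be the cone of $\zeta_M$. For a finite sequence $\boldsymbol\zeta$ of even classes, define $M\kos\boldsymbol\zeta$ by iteration, so that $M\kos\boldsymbol\zeta\cong(k\kos\boldsymbol\zeta)\otimes M$. This construction commutes with restriction along Hopf algebra maps. The following facts are standard; compare \cite[Section 5]{BIK1}.

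\begin{lemma}\label{lem:koszul}
Let $M\in\D(H)$.
\begin{enumerate}
\item[(a)] $M\kos\boldsymbol\zeta\in\thick(M)$, and each member of $\boldsymbol\zeta$ acts nilpotently on $M\kos\boldsymbol\zeta$.
\item[(b)] $M\kos(\zeta\zeta')\in\thick(M\kos\zeta,\,M\kos\zeta')$.
\item[(c)] If each member of $\boldsymbol\zeta$ acts nilpotently on $M$, then $M\in\thick(M\kos\boldsymbol\zeta)$.
\end{enumerate}
The same statements hold in $\StMod H$.
\end{lemma}

\begin{proof}
The long exact sequence shows that $\zeta^2$ acts as zero on $M\kos\zeta$, and the objects on which $\zeta$ acts nilpotently form a thick subcategory. This gives (a). Part (b) is the octahedral axiom. If $\zeta^n_M=0$, then $M$ is a summand of $M\kos\zeta^n$, so (c) follows from (b) by induction on the length of $\boldsymbol\zeta$.
\end{proof}

\subsection{Central series}

If $Z$ is a central Hopf subalgebra of $H$, then $\bar H=H/Z^+H$ is again a Hopf algebra.

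\begin{definition}\label{def:series}
A \emph{central series} for a local Hopf algebra $H$ is a sequence of quotients
\[
H=H_{(0)}\to H_{(1)}\to\dots\to H_{(n)}=k
\]
in which $H_{(i+1)}=H_{(i)}/Z_i^+H_{(i)}$ for a central Hopf subalgebra $Z_i$ of $H_{(i)}$.
\end{definition}

The existence of a central series is preserved by tensor products and by extension of the base field.

\begin{proposition}\label{prop:bilocal}
Suppose that $H$ and $H^*$ are local. Then the Drinfeld double of $H$ is local, and $H$ has a central series.
\end{proposition}

\begin{proof}
The double $\mathcal D$ contains $H^*$ and $H$ as subalgebras, and multiplication $H^*\otimes H\to\mathcal D$ is bijective. A simple $\mathcal D$-module has a nonzero $H$-invariant vector, so it is a quotient of $\mathcal D\otimes_Hk$. This module is free of rank one over the local algebra $H^*$. It therefore has a unique maximal $H^*$-submodule, and hence a unique maximal $\mathcal D$-submodule. So the trivial module is the only simple $\mathcal D$-module. Equivalently, every simple Yetter--Drinfeld module over $H$ is trivial.

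Assume $H\ne k$. The coproduct and the adjoint action $h\cdot x=\sum h_1xS(h_2)$ make $H$ a Yetter--Drinfeld module, with $k1$ as a submodule. A simple submodule of $H/k1$ is spanned by the image of some nonzero $x\in H^+$ with
\[
\Delta(x)-1\otimes x\in H\otimes1,\qquad h\cdot x-\varepsilon(h)x\in k1\quad(h\in H).
\]
Applying $\mathrm{id}\otimes\varepsilon$ to the first relation shows that $x$ is primitive. Applying $\varepsilon$ to the second gives $h\cdot x=\varepsilon(h)x$, so $hx=\sum(h_1\cdot x)h_2=xh$. Thus $x$ generates a central Hopf subalgebra $Z\neq k$. The quotient $\bar H$ is local, and so is the subalgebra $\bar H^*$ of $H^*$. Now use induction on the dimension.
\end{proof}

If $H$ is graded with $H_0=k$, then $H$ and $H^*$ are local. Hence the proposition reduces Corollary~\ref{corE} to the other results of the introduction.

\begin{lemma}\label{lem:height}
Let $k$ be perfect, and let $H\ne k$ be a local Hopf algebra with a central series. There is a central Hopf subalgebra $Z$ such that $\bar H=H/Z^+H$ has a central series and, as an algebra,
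\begin{equation}\label{eq:Z}
Z\cong k[z_1,\dots,z_r]/(z_1^p,\dots,z_r^p),\qquad r\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $Z_0\ne k$ in Definition~\ref{def:series}. For each $j\geq 0$ the $p^j$th powers in $Z_0$ form a Hopf subalgebra. Let $Z$ be the last of these that is different from $k$. Every element of $Z^+$ has $p$th power zero, which gives \eqref{eq:Z} by \cite[11.4]{Wa}. The image of $Z_0$ in $\bar H$ is a central Hopf subalgebra, and factoring it out yields $H_{(1)}$.
\end{proof}

\section{The cobar construction and finite generation}\label{sec:cobar}

Support theory requires finitely generated cohomology, and we also need $R_Z$ to be finite over $R_H$. Wilkerson \cite{Wi} proved finite generation for cocommutative connected graded Hopf algebras by combining central extensions, Kudo's transgression theorem and the ascending chain condition. We follow his plan. In place of Steenrod operations we use an Ore extension of the cobar construction.

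Throughout this section $H$ is a local Hopf algebra. Until Theorem~\ref{thm:fg} we fix a central Hopf subalgebra $Z$ of the form \eqref{eq:Z} and put $\bar H=H/Z^+H$.

\subsection{Transgressive cochains}\label{sec:trans}

Let $L=H^*$. The cobar construction $C(H)=\bigoplus_n(L^+)^{\otimes n}$ is the DG algebra dual to the bar construction of $H$, that is, the Koszul dual of $H$. Its cohomology is $R_H$. Its product is concatenation, and its differential is
\[
dc=1\otimes c+\sum_{i=1}^n(-1)^i\Delta_i(c)+(-1)^{n+1}c\otimes1,\qquad c\in(L^+)^{\otimes n},
\]
where $\Delta_i$ is the coproduct of $L$ applied to the $i$th factor. We also view cochains as multilinear forms on $H^+$. There is an inclusion $C(\bar H)\subseteq C(H)$, and the restriction $\rho\colon C(H)\to C(Z)$ vanishes on $C(\bar H)$ in positive degrees.

Let $v_i\in R_Z^2$ be the class of the square-zero extension
\[
\tilde Z=k[z_1,\dots,z_r]\big/\bigl(z_j^p\ (j\ne i),\ z_i^pz_1,\dots,z_i^pz_r\bigr)\longrightarrow Z .
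\]
Then $R_Z$ is a finite free module over the polynomial ring $k[v_1,\dots,v_r]$. The span of the $v_i$ is dual to the span of the relations $z_i^p$, compatibly with linear changes of the variables $z_i$.

\begin{lemma}\label{lem:trans}
For each $i$ there is $x\in C^2(H)$ such that $dx\in C^3(\bar H)$ and $\rho(x)$ represents $v_i$.
\end{lemma}

\begin{proof}
Put $s=z_i^p\in\tilde Z$. Choose a $Z$-basis of $H$ containing $1$, and let $\tilde H$ be the free $\tilde Z$-module on the same basis. Lifting the structure constants gives a unital $\tilde Z$-bilinear product on $\tilde H$, which need not be associative. The kernel of $\tilde H\to H$ is $s\tilde H\cong\bar H$. Let $\lambda\colon s\tilde H\to k$ correspond to the augmentation of $\bar H$. The associator of $\tilde H$ is $\tilde Z$-trilinear and takes values in $s\tilde H$, which is killed by $\tilde Z^+$. So it depends only on the images of its arguments in $\bar H$.

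Choose a linear lifting $a\mapsto\tilde a$ of $H^+$ to $\tilde H$ that carries $Z^+$ into $\tilde Z^+1$, and set
\[
x(a,b)=\lambda(\tilde a\tilde b-\widetilde{ab}).
\]
Its restriction to $Z$ is a cocycle defining $\tilde Z$. For $c\in H^+$, the form $\lambda$ vanishes on $(s\tilde H)\tilde c$ and on $\tilde c(s\tilde H)$. Consequently
\[
(dx)(a,b,c)=x(a,bc)-x(ab,c)=\lambda\bigl(\tilde a(\tilde b\tilde c)-(\tilde a\tilde b)\tilde c\bigr),
\]
and this depends only on the images of $a,b,c$ in $\bar H$.
\end{proof}

\subsection{An Ore extension}

The derivation in the next lemma is, up to sign, the cup-one product with $y$; see \cite{Ka}. Brackets denote graded commutators.

\begin{lemma}\label{lem:der}
Let $y\in C^3(\bar H)$ be a cocycle. There is a derivation $\partial$ of $C(H)$ of degree $2$ that preserves $C(\bar H)$ and satisfies
\[
d\partial-\partial d=[y,-],\qquad \rho\partial=0 .
\]
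\end{lemma}

\begin{proof}
For $a\in L$ let $a^{[n]}\in L^{\otimes n}$ be the iterated coproduct. Define a derivation $P$ of the tensor algebra on $L$ by $P(a)=a^{[3]}y$, the product being taken in the algebra $L^{\otimes3}$. Since $L^+$ is an ideal, $P$ preserves $C(H)$. It preserves $C(\bar H)$ because $\bar H^*$ is a Hopf subalgebra of $L$, and $\rho P=0$ because $\rho(y)=0$.

Let $a\in L^+$. The equation $dy=0$ says that $\sum_{i=1}^3(-1)^i\Delta_i(y)=-(1\otimes y+y\otimes1)$. Since each $\Delta_i$ is multiplicative,
\[
d(Pa)=1\otimes Pa+Pa\otimes1-a^{[4]}(1\otimes y+y\otimes1).
\]
On the other hand, $da=1\otimes a-\Delta a+a\otimes1$, and $P$ sends $1\in L$ to $y$. Hence
\[
P(da)=y\otimes a+1\otimes Pa-a^{[4]}(y\otimes1+1\otimes y)+Pa\otimes1+a\otimes y .
\]
So the odd derivations $Pd-dP$ and $[y,-]$ agree on the generators of $C(H)$. Take $\partial=-P$.
\end{proof}

\begin{proposition}\label{prop:lift}
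If $R_{\bar H}$ is noetherian, then some power of each $v_i$ is the restriction of a class in $R_H$. In particular, $R_Z$ is a finite $R_H$-module.
\end{proposition}

\begin{proof}
Take $x$ from Lemma~\ref{lem:trans}, put $y=dx$, and take $\partial$ from Lemma~\ref{lem:der}. Form the Ore extension $C(H)[\theta]$, with $\theta$ of degree $2$ and $\theta c-c\theta=\partial c$. The identity $d\partial-\partial d=[y,-]$ says precisely that $d\theta=y$ extends the differential to $C(H)[\theta]$. Since $\rho\partial=0$, the algebra map $\rho$ extends by $\rho(\theta)=0$.

Let $q=p^j$. In characteristic $p$ we have
\[
d(\theta^q)=\sum_{l=0}^{q-1}\theta^ly\,\theta^{q-1-l}=(\ad\theta)^{q-1}(y)=\partial^{q-1}(y).
\]
Call this element $y_j$. It is a cocycle in $C(\bar H)$ of degree $2q+1$.

By Jacobson's formula, $(a+b)^p-a^p-b^p$ is a linear combination of iterated commutators of $a$ and $b$. Also $\ad(\theta^{p^l})$ acts on $C(H)$ as $\partial^{p^l}$. Induction on $j$ therefore gives
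\[
(\theta-x)^q=\theta^q-x_j\quad\text{with }x_j\in C^{2q}(H).
\]
As $\theta-x$ is a cocycle, $dx_j=y_j$. Applying $\rho$ gives $\rho(x_j)=\rho(x)^q$.

The ideal of $R_{\bar H}$ generated by the classes of the $y_j$ is finitely generated. So for some $j$ we can write $y_j=\sum_{l<j}a_ly_l+db$, where the $a_l$ and $b$ are elements of $C(\bar H)$ of positive even degree and the $a_l$ are cocycles. Then $x_j-\sum_{l<j}a_lx_l-b$ is a cocycle whose restriction is $\rho(x)^{p^j}$.
\end{proof}

\subsection{Finite generation}

\begin{theorem}\label{thm:fg}
If $H$ has a central series, then $R_H$ is a finitely generated algebra.
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed and $H\ne k$. Choose $Z$ as in Lemma~\ref{lem:height}. By induction on the dimension, $R_{\bar H}$ is finite over the subalgebra generated by a finite sequence $\boldsymbol\zeta$ of even classes. By Lemma~\ref{lem:koszul}(a) and \eqref{eq:perfect}, $k\kos\boldsymbol\zeta$ is perfect over $\bar H$. Its inflation to $H$ therefore lies in $\thick(\bar H)$.

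Let $\boldsymbol\eta$ consist of even classes in $R_H$ restricting to powers of $v_1,\dots,v_r$. Since $H$ is free over $Z$, we have $\Hom^*(\bar H,k)\cong R_Z$, and this is finite over $k[\boldsymbol\eta]$. Hence $\bar H\kos\boldsymbol\eta$ is perfect over $H$, and so is $k\kos(\boldsymbol\zeta,\boldsymbol\eta)$.

Write $(\boldsymbol\zeta,\boldsymbol\eta)=(\chi_1,\dots,\chi_m)$ and $M_j=\Hom^*(k\kos(\chi_1,\dots,\chi_j),k)$. These are graded $k[\chi_1,\dots,\chi_m]$-modules that are bounded below, and $M_m$ is finite-dimensional. The module $M_{j-1}/\chi_jM_{j-1}$ embeds in a shift of $M_j$. By descending induction and the graded Nakayama lemma, every $M_j$ is finitely generated. This includes $M_0=R_H$.
\end{proof}

\part{Thick subcategories at a closed point}

\section{Background on supports}\label{sec:supp}

In this section and the next, $H$ is any local Hopf algebra for which $R_H$ is finitely generated. We collect the formal properties of support. It will matter that support depends only on the algebra structure of $H$.

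We identify $\Proj R_H$ with $\Proj R_H^{\mathrm{ev}}$ and write $V(-)$ for zero loci. Since $\D(H)=\thick(k)$, all the modules $\Hom^*(M,N)$ are finitely generated.

\begin{definition}
The \emph{support} $\supp M$ of $M\in\D(H)$ is the support of $\Hom^*(k,M)$ in $\Proj R_H$. For a closed point $\fm$, let $\T_\fm$ be the thick subcategory of $\stmod H$ consisting of the objects with support contained in $\{\fm\}$. We call $\T_\fm$ \emph{minimal} if each of its nonzero objects generates it.
\end{definition}

By \eqref{eq:perfect}, an object has empty support exactly when it is perfect.

\begin{lemma}\label{lem:supp}
Let $M,N\in\D(H)$, and let $\zeta$ be an even class.
\begin{enumerate}
\item[(a)] The modules $\Hom^*(M,k)$ and $\Hom^*(M,M)$ have support $\supp M$. The support of $\Hom^*(M,N)$ lies in $\supp M\cap\supp N$.
\item[(b)] $\supp(M\kos\zeta)=\supp M\cap V(\zeta)$. If $\supp M\subseteq V(\zeta)$, then $\zeta$ acts nilpotently on $M$.
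\item[(c)] If $\sigma$ is an algebra automorphism of $H$, then $\supp(\sigma^*M)=\{\sigma^*(\fp):\fp\in\supp M\}$.
\item[(d)] If $\supp M$ is finite, then $\gen M$ is generated by the subcategories $\gen M\cap\T_\fm$ with $\fm\in\supp M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $M$ and $N$ lie in $\thick(k)$, the support of $\Hom^*(M,N)$ is contained in those of $\Hom^*(M,k)$ and $\Hom^*(k,N)$. Conversely, $\Hom^*(M,k)$ and $\Hom^*(k,M)$ are modules over $\Hom^*(M,M)$.

(b) The first assertion follows from the long exact sequence and Nakayama's lemma, and the second from (a).

(c) Restriction along $\sigma$ is an equivalence that fixes $k$ and respects Yoneda composition.

(d) If $\supp M$ has at least two points, choose even classes $\zeta$ and $\zeta'$ such that $\zeta\zeta'$ vanishes on $\supp M$ but neither factor vanishes on all of it. By Lemma~\ref{lem:koszul}, $\gen M=\gen{M\kos\zeta,\,M\kos\zeta'}$. Both generators have smaller support, so induction applies.
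\end{proof}

In particular, every closed subset of $\Proj R_H$ is the support of some $k\kos\boldsymbol\zeta$.

\begin{lemma}\label{lem:orth}
Every thick subcategory of $\stmod H$ is a two-sided tensor ideal. If two thick subcategories $\cat M$ and $\cat N$ have zero intersection, then $\tExt^*(M,N)=0$ for all $M\in\cat M$ and $N\in\cat N$.
\end{lemma}

\begin{proof}
The first assertion holds because $k$ generates. The dual $M^*$ is a summand of $M^*\otimes M\otimes M^*$, so it lies in $\cat M$. Thus $N\otimes M^*$ lies in $\cat M\cap\cat N=0$, and $\tExt^*(M,N)\cong\tExt^*(k,N\otimes M^*)=0$.
\end{proof}

\section{Connectedness}\label{sec:conn}

We show here that $\T_\fm$ is not a product of two smaller categories. This complements Carlson's theorem \cite{Ca2} that a module with disconnected support decomposes. The proof imitates the deduction of Zariski's connectedness theorem from the theorem on formal functions. For related results in symmetric tensor triangular geometry, see \cite{Sa}.

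\begin{proposition}\label{prop:conn}
Let $\fm$ be a closed point. Suppose that $\T_\fm$ is generated by thick subcategories $\cat M$ and $\cat N$, with no nonzero morphisms between them in either direction. Then $\cat M=0$ or $\cat N=0$.
\end{proposition}

\begin{proof}
We work in $\stmod H$. The objects $M\oplus N$ with $M\in\cat M$ and $N\in\cat N$ form a thick subcategory, so they exhaust $\T_\fm$. Projection onto the first summand is a natural idempotent endomorphism $e$ of the identity functor of $\T_\fm$.

Let $h(X)$ be the localization of $\tExt^*(k,X)$ at the even classes outside $\fm$. Tate cohomology agrees with ordinary cohomology in high degrees, so $h(X)=\Hom^*(k,X)_\fm$. In particular, $h(X)$ is a noetherian module over $h(k)=(R_H)_\fm$, and the degree zero part $h(k)^0$ is a local ring. If $X\in\T_\fm$, then even classes outside $\fm$ act invertibly on $X$ by Lemma~\ref{lem:supp}(b), so $h(X)=\tExt^*(k,X)$.

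We first prove the following claim. \emph{If $\varphi\colon X\to K$ is a morphism with $K\in\T_\fm$, and $\zeta\in\fm$ is an even class, then for some $n$ the map $\varphi$ extends to a map $\varphi'\colon X\kos\zeta^n\to K$ such that $h(\varphi')$ and $h(\varphi)$ have the same image.}

Choose $a$ such that $\zeta^a$ acts as zero on $K$. Then $\varphi$ extends to $X\kos\zeta^a$. Choose $b$ such that $\zeta^b$ kills all $\zeta$-power torsion in $h(X)$. There is a morphism between the triangles defining $X\kos\zeta^{a+b}$ and $X\kos\zeta^a$ that is the identity on $X$ and is $\zeta^b$ on the shifted copy of $X$. The boundary of any element of $h(X\kos\zeta^{a+b})$ is $\zeta$-power torsion. Its image in $h(X\kos\zeta^a)$ therefore has zero boundary, and so comes from $h(X)$. This proves the claim with $n=a+b$.

Now let $\eta\colon k\to K$ be any morphism with $K\in\T_\fm$. Apply the claim successively to even classes that generate $\fm$ up to radical. We obtain a factorization
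\[
k\xrightarrow{\ \eta'\ }K'\xrightarrow{\ g\ }K
\]
of $\eta$, where $K'\in\T_\fm$ and the image of $h(g)$ is $h(k)\eta$. By naturality $e\eta=ge\eta'$. Hence $e\eta=c\eta$ for some $c\in h(k)^0$.

Suppose that $\cat M$ and $\cat N$ are both nonzero. After shifting, we can find nonzero morphisms $\alpha\colon k\to M$ and $\beta\colon k\to N$ with $M\in\cat M$ and $N\in\cat N$. For $\eta=(\alpha,\beta)$, the equation $e\eta=c\eta$ says that $(1-c)\alpha=0$ and $c\beta=0$. This is impossible, because $c$ or $1-c$ is a unit.
\end{proof}

\section{Shearing a central extension}\label{sec:shear}

In this section $k$ is algebraically closed. Let $U=k[w]/(w^p)$ with $w$ primitive, and let $u\in R_U^2$ be the class of the extension $k[w]/(w^{p+1})$. We keep the name $u$ for its inflation to any tensor product with a factor $U$. Our aim is the following result.

\begin{theorem}\label{thm:min}
Let $H$ be a local Hopf algebra with a central series, and let $A=H\otimes U$. If $\fm$ is a closed point of $\Proj R_A$ with $u\notin\fm$, then $\T_\fm$ is minimal.
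\end{theorem}

We use induction on $\dim H$. Suppose $H=k$. A non-projective $U$-module has an indecomposable summand $X$ of dimension less than $p$. Then $k$ is a summand of $X\otimes X^*$, so $X$ generates $\stmod U$.

From now on $H\ne k$. Choose $Z$ as in Lemma~\ref{lem:height}, and assume the theorem for $\bar A=\bar H\otimes U=A/Z^+A$. Fix $\fm$ as in the statement.

\subsection{A family of automorphisms}

For $t=(t_1,\dots,t_r)\in k^r$, let $\sigma_t$ be the algebra automorphism of $A$ given by
\[
\sigma_t|_H=\mathrm{id},\qquad\sigma_t(w)=w+\sum t_iz_i .
\]
It is well defined because the $z_i$ are central and $z_i^p=0$. It need not preserve the coproduct. We have $\sigma_s\sigma_t=\sigma_{s+t}$, so
\[
W=\{t\in k^r:\sigma_t^*(\fm)=\fm\}
\]
is a group. By Lemma~\ref{lem:supp}(c), the equivalence $\sigma_{t!}=\sigma_{-t}^*$ preserves $\T_\fm$ if $t\in W$, and otherwise carries it to the category belonging to a different point.

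Let $G=A\otimes Z$, and write $z_i'$ for $1\otimes z_i$. We regard $v_1,\dots,v_r$ as classes in $R_G=R_A\otimes R_Z$. There are two Hopf algebra maps
\[
\pi,\mu\colon G\to A,\qquad\pi(a\otimes z)=a\varepsilon(z),\quad\mu(a\otimes z)=az .
\]
Let $\iota_0\colon A\to G$ be the inclusion of the first factor. Let $\tau_t$ be the algebra automorphism of $G$ that fixes $H$ and the $z_i'$ and sends $w$ to $w+\sum t_iz_i'$. Put $\iota_t=\tau_t\iota_0$. Then
\begin{equation}\label{eq:maps}
\pi\iota_t=\mathrm{id},\qquad\mu\iota_t=\sigma_t,\qquad\tau_t^*(u)=u,\qquad\tau_t^*(v_i)=v_i+t_i^pu .
\end{equation}
For the last two formulas, note that $\tau_t$ induces a linear change of variables on the quotient $U\otimes Z$ of $G$, and use the description of $u$ and the $v_i$ in Section~\ref{sec:trans}.

\begin{lemma}\label{lem:finite}
The closed subset $\Omega=V(\pi^*\fm)\cap V(\mu^*\fm)$ of $\Proj R_G$ is finite and does not meet $V(u)$. The group $W$ is finite.
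\end{lemma}

\begin{proof}
Let $\fn$ be a homogeneous prime of $R_G$ containing $\pi^*\fm$, $\mu^*\fm$ and $u$. Since $\pi^*u=\mu^*u=u$ and $u\notin\fm$, it contains $\pi^*(R_A^{>0})$ and $\mu^*(R_A^{>0})$. The first of these generates the kernel of the restriction $R_G\to R_Z$ to $1\otimes Z$. The second maps onto the image of $R_A^{>0}$ under restriction to $Z\subseteq A$. By Proposition~\ref{prop:lift}, this image generates an ideal of finite codimension in $R_Z$. Thus $\fn=R_G^{>0}$. So the projective variety $\Omega$ misses the hypersurface $V(u)$, and is therefore finite.

For $t\in W$, the prime $(\iota_t^*)^{-1}(\fm)$ belongs to $\Omega$ and contains all the classes $v_i-t_i^pu$, by \eqref{eq:maps}. As it does not contain $u$, it determines $t$. Hence $W$ is finite.
\end{proof}

Write $\Res_t$ and $\Ind_t$ for restriction and induction along $\iota_t$. Both are exact and preserve free modules.

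\begin{lemma}\label{lem:graphs}
Let $T\in\D(G)$.
\begin{enumerate}
\item[(a)] $\Ind_t\Res_tT\in\thick(T)$ for every $t\in k^r$.
\item[(b)] If $\supp T\subseteq\Omega$, then $T\in\gen{\Ind_t\Res_tT:t\in k^r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\iota_0$ is a Hopf algebra map, so $\Ind_0\Res_0T\cong\Ind_0k\otimes T$ by \eqref{eq:proj}. This lies in $\thick(T)$. Transporting the conclusion along the algebra automorphism $\tau_t$ gives (a).

Next, $k\kos(v_1,\dots,v_r)$ is inflated from a perfect complex over the quotient $Z$ of $G$. The free $Z$-module of rank one inflates to $\Ind_0k$. Hence
\[
T\kos(v_1,\dots,v_r)\in\thick(\Ind_0k\otimes T).
\]
By Lemmas~\ref{lem:koszul}(c) and~\ref{lem:supp}(b), we get the case $t=0$ of the implication
\[
\supp T\subseteq V(v_1-t_1^pu,\dots,v_r-t_r^pu)\ \Longrightarrow\ T\in\thick(\Ind_t\Res_tT).
\]
The general case follows by transport along $\tau_t$, using \eqref{eq:maps} and Lemma~\ref{lem:supp}(c).

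Since $k$ is algebraically closed, each closed point outside $V(u)$ lies in one of these zero loci. Suppose $\supp T\subseteq\Omega$. By Lemma~\ref{lem:supp}(d), $\gen T$ is generated by objects $T'\in\gen T$ supported at single points of $\Omega$. For each of them and a suitable $t$ we have $T'\in\gen{\Ind_t\Res_tT'}\subseteq\gen{\Ind_t\Res_tT}$. This proves (b).
\end{proof}

\subsection{Generation by translates}

\begin{proposition}\label{prop:translates}
If $X$ is a nonzero object of $\T_\fm$, then $\T_\fm=\gen{\sigma_{t!}X:t\in W}$.
\end{proposition}

\begin{proof}
Let $Y$ be another nonzero object of $\T_\fm$. We represent $X$ and $Y$ by modules. Choose a sequence $\boldsymbol\zeta$ of even classes with zero locus $\{\fm\}$, and put $K=k\kos\boldsymbol\zeta$.

\emph{Step 1: passage to $\bar A$.}
The class $u$ acts as zero on $\Hom^*(\bar A,k)\cong R_Z$, so $\fm\notin\supp\bar A$. By Lemma~\ref{lem:supp}(a), the space $\Ext^*_Z(k,X)\cong\Hom^*(\bar A,X)$ is finite-dimensional. Hence $X$ is projective over $Z$. For $\bar X=X/Z^+X$ it follows that
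\[
\Ext^*_{\bar A}(\bar X,k)\cong\Ext^*_A(X,k)
\]
as $R_{\bar A}$-modules. So the support of $\bar X$ over $\bar A$ is $\{\bar\fm\}$, where $\bar\fm$ is the preimage of $\fm$ in $R_{\bar A}$. This is a closed point not containing $u$. The same applies to $\bar Y$.

By the induction hypothesis, $\bar Y\in\thick(\bar X,\bar A)$ in $\D(\bar A)$. Inflate to $A$ and tensor with $K$. The object $K\otimes\bar A$ has empty support, so it is perfect. Thus in $\D(A)$ we have
\begin{equation}\label{eq:step1}
K\otimes\bar Y\in\gen{K\otimes\bar X}.
\end{equation}

\emph{Step 2: passage to $G$.}
Let $\Phi$ be the left derived functor of $\mu_!$. It is an exact functor from $\D(G)$ to the bounded above derived category of $A$. By \eqref{eq:maps},
\[
\Phi(G)\cong A,\qquad\Phi\circ\Ind_t\cong\sigma_{t!}.
\]
The algebra $G$ is the tensor product of $A$ and the truncated polynomial algebra on the elements $z_i'-z_i$, and $\mu$ is the projection that kills these elements. They act on $\pi^*X$ as $-z_i$. Since $X$ is projective over $Z$, we get $\Phi(\pi^*X)\cong\bar X$. Put
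\[
T_X=\mu^*K\otimes\pi^*X\cong(\pi^*X)\kos\mu^*\boldsymbol\zeta ,
\]
and define $T_Y$ in the same way. By \eqref{eq:proj},
\[
\Phi(T_X)\cong K\otimes\bar X,\qquad\Phi(T_Y)\cong K\otimes\bar Y .
\]
The classes $\pi^*\boldsymbol\zeta$ and $\mu^*\boldsymbol\zeta$ act nilpotently on $T_X$, so $\supp T_X\subseteq\Omega$.

\emph{Step 3: $K\otimes\bar X$ is built from translates of $X$.}
Put
\[
N_t=\Phi(\Ind_t\Res_tT_X)\cong\sigma_{t!}\Res_tT_X .
\]
By Lemma~\ref{lem:graphs}(b), $K\otimes\bar X\in\gen{N_t:t\in k^r}$. We have $T_X\in\thick(\pi^*X)$ and $\Res_t\pi^*X=X$, so $N_t\in\thick(\sigma_{t!}X)$. On the other hand, Lemma~\ref{lem:graphs}(a) gives $N_t\in\thick(K\otimes\bar X)$, so $\supp N_t\subseteq\{\fm\}$. Together these show that $N_t$ is perfect unless $t\in W$. Therefore
\begin{equation}\label{eq:step3}
K\otimes\bar X\in\gen{\sigma_{t!}X:t\in W}.
\end{equation}

\emph{Step 4: $Y$ is built from $K\otimes\bar Y$.}
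Since $\iota_0$ is a Hopf algebra map, $\Res_0T_Y=K\otimes Y$. By Lemma~\ref{lem:graphs}(a),
\[
K\otimes Y\cong\Phi(\Ind_0\Res_0T_Y)\in\thick(K\otimes\bar Y).
\]
Also $Y\in\thick(K\otimes Y)$ by Lemma~\ref{lem:koszul}(c). Combining this with \eqref{eq:step1} and \eqref{eq:step3} gives $Y\in\gen{\sigma_{t!}X:t\in W}$.
\end{proof}

\subsection{Minimality}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
The finite group $W$ acts on the set of thick subcategories of $\T_\fm$. Let $\cat L$ be a nonzero one. Among the nonzero subcategories of $\cat L$ that are intersections of $W$-translates of $\cat L$, choose a minimal one $\cat M$. If $\cat M'$ is a translate of $\cat M$, then $\cat M\cap\cat M'$ is $0$ or $\cat M$. In the second case $\cat M'=\cat M$, because $W$ is finite.

Let $\cat N$ be generated by the translates different from $\cat M$. By Lemma~\ref{lem:orth}, there are no nonzero morphisms between $\cat M$ and $\cat N$ in either direction. By Proposition~\ref{prop:translates}, they generate $\T_\fm$. Proposition~\ref{prop:conn} now forces $\cat N=0$. Hence $\cat L=\cat M=\T_\fm$.
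\end{proof}

\part{Classification theorems}

\section{Thick subcategories}\label{sec:thick}

We now remove the auxiliary factor $U$ and the restriction to closed points. From here on $k$ is any field of characteristic $p$, and $H$ is a local Hopf algebra with a central series.

\subsection{The classification}

We use finite localization in $\StMod H$; see \cite{Ne,Ri}. For finite-dimensional modules $X$ and $Y$, there is a map $Y\to N$ whose cone is in the localizing subcategory generated by $X$, with $\tExt^*(X,N)=0$. The object $Y$ lies in that localizing subcategory if and only if it lies in $\gen X$. Otherwise $Y\to N$ is nonzero. The module $N$ is the homotopy colimit of a sequence of cones on countable sums of shifts of $X$, so it can be taken to have countable dimension.

\begin{theorem}\label{thm:thick}
Let $X$ and $Y$ be $H$-modules. Then $Y\in\gen X$ if and only if $\supp Y\subseteq\supp X$. Consequently, sending $V$ to $\{M:\supp M\subseteq V\}$ is a bijection from the specialization closed subsets of $\Proj R_H$ to the thick subcategories of $\stmod H$.
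\end{theorem}

\begin{proof}
The second assertion follows from the first, since every closed set is a support and $\Proj R_H$ is noetherian. In the first assertion, only the ``if'' direction needs proof.

\emph{Step 1: extension of the base field.}
Let $k'$ be an uncountable algebraically closed extension of $k$. An inclusion of supports is preserved on extending scalars to $k'$. If $k'\otimes Y\in\gen{k'\otimes X}$, then restriction of scalars shows that $Y$ is in the localizing subcategory generated by $X$, and hence in $\gen X$. So we may assume $k=k'$.

Fix $X$, and suppose that $Y$ is a counterexample with minimal support. Choose $Y\to N$ as above. Then $E=\tExt^*(Y,N)$ is a nonzero graded module of countable dimension. If an even class $\zeta$ does not vanish on all of $\supp Y$, then $Y\kos\zeta\in\gen X$ by minimality. It follows that $\zeta$ acts bijectively on $E$.

\emph{Step 2: the support of $Y$ is finite.}
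Here we use the countability argument of Amitsur \cite{Am}. If $\supp Y$ has positive dimension, there are even classes $f$ and $g$ of the same degree that are algebraically independent modulo some prime in $\supp Y$. Every nonzero form in $f$ and $g$ then acts bijectively on $E$. So each $E^j$ is a vector space over the field $k(f/g)$. This field has uncountable dimension over $k$, and we get $E=0$, a contradiction.

\emph{Step 3: passage to $A=H\otimes U$.}
Choose an even class $f$, of degree $2n$, that vanishes at no point of $\supp Y$. Regard $H$-modules as $A$-modules on which $w$ acts as zero. For $M=X$ or $Y$, put
\[
M'=M\kos(f-u^n)\in\D(A).
\]
Since $\Ext^*_A(k,M)=\Ext^*_H(k,M)\otimes R_U$, the support of $M'$ is defined by $f-u^n$ and the annihilator of $\Ext^*_H(k,M)$. Thus $\supp Y'\subseteq\supp X'$. Moreover $\supp Y'$ misses $V(u)$, so it is finite.

For each $\fm\in\supp Y'$, the category $\gen{X'}$ contains a Koszul object on $X'$ with support $\{\fm\}$. By Theorem~\ref{thm:min} it contains $\T_\fm$. Lemma~\ref{lem:supp}(d) now gives $Y'\in\gen{X'}$.

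\emph{Step 4: return to $H$.}
We have $\Ext^*_A(M,N)\cong\Ext^*_H(M,N)\otimes R_U$. As $R_U$ is free over $k[u]$, the operator $f-u^n$ is injective on this space, with cokernel isomorphic to $\Ext^*_H(M,N)\otimes R_U^{<2n}$. Up to a shift, this cokernel is $\Ext^*_A(M',N)$. So $\Ext^*_A(M',N)$ vanishes in high degrees if and only if $\Ext^*_H(M,N)$ does.

The objects $T\in\D(A)$ for which $\Ext^*_A(T,N)$ vanishes in high degrees form a thick subcategory containing $A$. It contains $X'$, since $\tExt^*(X,N)=0$, and hence it contains $Y'$. We conclude that $E^j=0$ for $j\gg0$. But $f$ acts bijectively on $E$, so $E=0$. This contradiction completes the proof.
\end{proof}

This establishes Theorem~\ref{thmA}.

\subsection{Tensor products and the spectrum}\label{sec:tpp}

\begin{proof}[Proof of Corollary~\ref{corC}]
By Lemma~\ref{lem:orth}, $M\otimes N$ lies in $\gen M\cap\gen N$, which gives one inclusion. For the other, choose $\boldsymbol\zeta$ with zero locus $\supp M$. By Theorem~\ref{thm:thick}, $k\kos\boldsymbol\zeta\in\gen M$, so $N\kos\boldsymbol\zeta\in\gen{M\otimes N}$. The support of $N\kos\boldsymbol\zeta$ is $\supp M\cap\supp N$.
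\end{proof}

Following \cite{NVY1}, a proper thick ideal $\cat P$ is \emph{prime} if $\cat I\otimes\cat J\subseteq\cat P$ implies $\cat I\subseteq\cat P$ or $\cat J\subseteq\cat P$, for thick ideals $\cat I$ and $\cat J$. The spectrum is the set of primes, with the sets $\{\cat P:M\notin\cat P\}$ as a basis of closed sets. The categorical center of \cite{NVY2} is generated by the cohomology classes whose left and right actions agree on every simple module. For local $H$ it is $R_H$.

\begin{proof}[Proof of Corollary~\ref{corD}]
For $\fp\in\Proj R_H$, the ideal $\cat P_\fp=\{M:\fp\notin\supp M\}$ is prime by Corollary~\ref{corC}.

Conversely, let $\cat P$ be prime. If $M,N\notin\cat P$, then $M\otimes N\notin\cat P$, since $\gen M\otimes\gen N\subseteq\gen{M\otimes N}$. So the supports of the objects outside $\cat P$ are closed under finite intersections, and there is a least one $V$. By Theorem~\ref{thm:thick}, $M\notin\cat P$ if and only if $V\subseteq\supp M$. As $\cat P$ is closed under finite direct sums, $V$ is irreducible. Hence $\cat P=\cat P_\fp$ for its generic point $\fp$.

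The closed subsets of $\Proj R_H$ are exactly the supports, so $\fp\mapsto\cat P_\fp$ is a homeomorphism. An even class $\zeta$ belongs to $\fp$ exactly when $k\kos\zeta\notin\cat P_\fp$. The inverse homeomorphism is therefore the comparison map of \cite{NVY2}. The predicted description of the thick ideals is Theorem~\ref{thm:thick}.
\end{proof}

\section{Localizing subcategories}\label{sec:loc}

In this section modules over $H$ may be infinite-dimensional. We deduce Theorem~\ref{thmB} from Theorem~\ref{thm:thick} by reduction to the diagonal. Put $R=R_H^{\mathrm{ev}}$.

We recall what is needed from \cite{BIK1,BIK2}. For $\fp\in\Proj R$, let $\Gamma_\fp$ be the localizing subcategory of modules $X$ for which $\tExt^*(k,X)$ is $\fp$-local and $\fp$-torsion. Since $R$ is noetherian of finite Krull dimension, the local-global principle holds. The category $\StMod H$ is then \emph{stratified} if no $\Gamma_\fp$ has a proper nonzero localizing subcategory. This is equivalent to the condition that $\tExt^*(X,Y)\ne0$ for all nonzero $X,Y\in\Gamma_\fp$, and it implies that support classifies the localizing subcategories \cite[Corollary 3.5, Lemma 4.1 and Theorem 4.2]{BIK2}.

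For $\zeta\in R$, write $\delta(\zeta)=\zeta\otimes1-1\otimes\zeta\in R_{H\otimes H}$. Let $B=\Delta_!k$ be the $H\otimes H$-module induced from $k$ along the coproduct.

\begin{lemma}\label{lem:diag}
If the even classes $\zeta_1,\dots,\zeta_m$ generate $R$, then
\[
k\kos(\delta(\zeta_1),\dots,\delta(\zeta_m))\in\gen B\quad\text{in }\D(H\otimes H).
\]
\end{lemma}

\begin{proof}
We have $\Hom^*(B,k)\cong R_H$, on which $R_H\otimes R_H$ acts by the cup product. So $\supp B$ is defined by the kernel of multiplication. The elements $\delta(\zeta_i)$ generate this kernel up to radical. Since $H\otimes H$ has a central series, Theorem~\ref{thm:thick} applies.
\end{proof}

\begin{theorem}\label{thm:strat}
If $\fp\in\Proj R$ and $X,Y$ are nonzero objects of $\Gamma_\fp$, then $\tExt^*(X,Y)\ne0$. Hence $\StMod H$ is stratified by $R_H$.
\end{theorem}

\begin{proof}
An even class in $\fp$ acts locally nilpotently on $\tExt^*(k,X)\ne0$, so its cone on $X$ is again a nonzero object of $\Gamma_\fp$. Replacing $X$ and $Y$ by Koszul objects, we may assume that $\fp^n$ acts as zero on both, for some $n$. Homogeneous elements outside $\fp$ act invertibly on them.

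\emph{Step 1: a cohomological functor.}
Let $X^\bullet$ and $Y^\bullet$ be complete resolutions. The Hom complex $\mathcal H=\Hom_k(X^\bullet,Y^\bullet)$ is an acyclic complex of injective $H\otimes H$-modules under the action $((a\otimes b)\varphi)(x)=a\varphi(S(b)x)$. Therefore
\[
F(T)=H^*\Hom_{H\otimes H}(T,\mathcal H)
\]
is a cohomological functor on $\D(H\otimes H)$, with values in graded $R\otimes R$-modules. We have $F(H\otimes H)=0$ and, by adjunction, $F(B)\cong\tExt^*(X,Y)$. By Lemma~\ref{lem:diag}, it suffices to show that $F$ is nonzero on a Koszul object of the kind considered there.

For bounded complexes $T_1$ and $T_2$ of finite-dimensional $H$-modules, with external tensor product $T_1\boxtimes T_2$, there is a natural isomorphism
\[
\Hom_{H\otimes H}(T_1\boxtimes T_2,\mathcal H)\cong\Hom_k\bigl(k\otimes_H(T_2\otimes X^\bullet),\,\Hom_H(T_1,Y^\bullet)\bigr).
\]
Thus $F(k)\cong\Hom^*_k(M,N)$, where $M=H^*(k\otimes_HX^\bullet)$ is the Tate homology of $X$ and $N=\tExt^*(k,Y)$. The two copies of $R$ act through $\zeta_Y$ on $N$ and through $\zeta_X$ on $M$. In particular, $\delta(\zeta)$ acts by $\varphi\mapsto\zeta\varphi-\varphi\zeta$. Both $M$ and $N$ are $\fp$-local and killed by $\fp^n$. They are nonzero because $H$ is local and $X$ and $Y$ are not projective.

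\emph{Step 2: parameters for $R/\fp$.}
Choose even classes $\zeta_1,\dots,\zeta_d$ whose images give a Noether normalization of $R/\fp$, and extend them to generators $\zeta_1,\dots,\zeta_m$ of $R$. For $j\le d$, let $P_j$ be the graded field of fractions of $k[\zeta_1,\dots,\zeta_j]$. Then $M$ and $N$ are $P_j$-modules, and $N$ is graded injective over $P_{j-1}[\zeta_j]$. Apply $\Hom^*(-,N)$ to the standard two-term resolution of $M$ over $P_{j-1}[\zeta_j]$. This gives an exact sequence
\[
0\to\Hom^*_{P_j}(M,N)\to\Hom^*_{P_{j-1}}(M,N)\xrightarrow{\ \delta(\zeta_j)\ }\Hom^*_{P_{j-1}}(M,N)\to0 .
\]
Put $K_j=k\kos(\delta(\zeta_1),\dots,\delta(\zeta_j))$. By induction on $j$ we obtain $F(K_d)\cong\Hom^*_{P_d}(M,N)$ as $R\otimes R$-modules.

\emph{Step 3: localization on the diagonal.}
The graded local ring $\Lambda=R_\fp/\fp^nR_\fp$ is finite over $P_d$. Hence $R\otimes R$ acts on $F(K_d)$ through the graded artinian ring $\Lambda\otimes_{P_d}\Lambda$. Let $\fq\subset R\otimes R$ be the preimage of $\fp$ under multiplication. It corresponds to a maximal homogeneous ideal of this artinian ring, so $F(K_d)_\fq$ is killed by a power of $\fq$.

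Up to shift, the graded residue field of $\Lambda$ is a quotient of $M$ and a submodule of $N$. The resulting map $M\to N$ has annihilator $\fq$. Therefore $F(K_d)_\fq\ne0$.

Each $\delta(\zeta_j)$ lies in $\fq$. A nilpotent operator on a nonzero module is not invertible. So the long exact sequences show, successively for $j=d+1,\dots,m$, that $F(K_j)_\fq$ is nonzero and killed by a power of $\fq$. In particular $F(K_m)\ne0$, as required.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}
A unipotent finite group scheme has a central series of subgroup schemes, so its group algebra has a central series. A commutative local Hopf algebra has one of length at most one. For these two families, Theorems~\ref{thmA} and~\ref{thmB} are known: see \cite{BCR,BIK3,FP,BIKP} for the first, and the results on complete intersections in \cite{CI,St} for the second. Our theorems also cover the local Hopf algebras obtained from them by iterated central extensions, which in general are neither commutative nor cocommutative.
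\end{example}

\begin{example}\label{ex:closure}
Let $H$ and $H^*$ be local. This property clearly passes to Hopf subalgebras, to Hopf quotients and to the dual. The Drinfeld double is local by Proposition~\ref{prop:bilocal}, and its dual is local because as an algebra it is a tensor product of two augmented local algebras.

A cocycle deformation $H^\gamma$ has the same coalgebra as $H$, so it is connected. Its category of Yetter--Drinfeld modules is equivalent to that of $H$ \cite{MO}. So the double of $H^\gamma$ has only one simple module, and its subalgebra $H^\gamma$ is local. Dually, the class is closed under Drinfeld twists.

Corollary~\ref{corE} thus applies to every Hopf algebra obtained by these operations, in any order, from connected graded Hopf algebras and from group algebras of infinitesimal unipotent group schemes.
\end{example}

\end{document}
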